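\documentclass{gtart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{section}

\def\R{\mathbb R}
\def\T{\mathcal T}
\newcommand{\PML}{\mathop{\rm PML}\nolimits}

\begin{document}

\title{Nonstandard bridge trisections of the unknotted $2$--sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\shorttitle{Nonstandard bridge trisections}
\authors{}
\address{}

\begin{abstract}
A bridge trisection is a decomposition of a surface in $S^4$ into three systems of trivial disks. It plays the role for Morse $2$--functions that a bridge position of a knot plays for Morse functions. By a theorem of Otal, every bridge position of the unknot is standard. We show that the $4$--dimensional analog is false, answering a question of Meier and Zupan: the unknotted $2$--sphere has infinitely many bridge trisections of one fixed bridge number, none of them stabilized or decomposable as a sum. The same conclusion holds for every closed surface in $S^4$.
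\end{abstract}

\maketitlepage

\section{Introduction}

A bridge trisection of a closed smooth surface $K\subset S^4$ is a position of $K$ relative to the simplest Morse $2$--function $S^4\to B^2$, the one with a single definite fold. The preimages of three sectors of $B^2$ are $4$--balls. We ask that $K$ meet each $4$--ball in trivial disks, and meet each of the three $3$--balls between them in $b$ trivial arcs. If the numbers of disks are $c_1,c_2,c_3$, we have a $(b;c_1,c_2,c_3)$--bridge trisection.

Meier and Zupan~\cite{MZ} introduced this structure and proved that every surface has one, unique up to a stabilization move which raises $b$. The unknotted sphere has a $1$--bridge trisection, and this trisection and its stabilizations are called {\em standard}. They showed that bridge trisections with $b\le 3$ hold no surprises, and asked whether an unknotted surface can have a nonstandard bridge trisection at all. Our main result answers this for the sphere.

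\begin{theorem}[Nonuniqueness] \label{T:Unknot}
The unknotted $2$--sphere in $S^4$ has infinitely many pairwise non-diffeomorphic $(130;37,37,58)$--bridge trisections, none of which is stabilized or is a nontrivial connected or distant sum. In particular, none of them is standard.
\end{theorem}

We tell these apart by an integer $\iota(\T)$, defined in Section~2, which measures how far the three tangles of $\T$ are from having disjoint compressing disks. The argument applies to all surfaces, connected or not and orientable or not.

\begin{theorem}[Nonfiniteness] \label{T:General}
Suppose that $K\subset S^4$ has an $(r;c_1,c_2,c_3)$--bridge trisection. Then $K$ has a sequence $\T_n$ of $(2r+128;\,c_1+36,\,c_2+36,\,c_3+r+56)$--bridge trisections with $\iota(\T_n)\ge n-C$, where $C$ does not depend on $n$. Infinitely many of the $\T_n$ are pairwise non-diffeomorphic, and for large $n$ they are neither stabilized nor nontrivial sums.
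\end{theorem}

One dimension lower the situation is the opposite:

\begin{theorem}[Otal~\cite{Otal}] \label{T:Otal}
Every bridge position of the unknot in $S^3$ is obtained from the $1$--bridge position by stabilizations.
\end{theorem}

\begin{remark}
Otal's theorem says that a bridge position of the unknot can be simplified monotonically. Theorem~\ref{T:Unknot} gives tri-plane diagrams of the unknotted sphere for which every sequence of moves to the trivial diagram must first raise the bridge number.
\end{remark}

The question belongs to the existence and uniqueness program for Morse $2$--functions begun by Gay and Kirby in~\cite{GKIndefinite}. That program led them to trisections of $4$--manifolds~\cite{GKTrisect}, which are unique after stabilization. Uniqueness after stabilization for bridge trisections in an arbitrary $4$--manifold is due to Hughes, Kim and Miller~\cite{HKM}. Whether stabilization is really needed for the simplest objects was asked for $S^4$ by Meier, Schirmer and Zupan~\cite{MSZ}, and for unknotted surfaces in~\cite{MZ}.

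The closest earlier nonuniqueness results are those of Islambouli~\cite{Islambouli} for $4$--manifolds and of Joseph, Meier, Miller and Zupan~\cite{JMMZ1} for knotted surfaces. Both rest on Nielsen classes of generators of a fundamental group, and so they give nothing for the unknotted sphere, whose group is infinite cyclic. Disjointness of compressing curves, in the form of weak reducibility, has been studied by Aranda and Zupan~\cite{AZ} and by Lewis-Monkman~\cite{LM}.

Our obstruction is a pigeonhole argument about twisting. Call a multicurve on the bridge sphere {\em disk-busting} for a tangle if all of its complementary pieces are incompressible. We construct a bridge trisection $(T_\alpha,T_\beta,T_\gamma)$ with disjoint curves $x_2$ and $y_3$ such that
\begin{center}
$x_2$ is disk-busting for $T_\alpha$, \quad $y_3$ for $T_\gamma$, \quad and $x_2\cup y_3$ for $T_\beta$.
\end{center}
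Then we twist $T_\alpha$ many times about $x_2$, and $T_\gamma$ many times about $y_3$. Afterwards every compressing curve of the first tangle spirals around $x_2$, and every compressing curve of the third spirals around $y_3$. But a compressing curve of $T_\beta$ must cross one of $x_2$ and $y_3$ without spiralling.

Most of the work goes into arranging that this twisting produces bridge trisections of the same surface. The twists come from regluing $S^4$ along a hypersurface $P\cong Z\times S^1$ disjoint from $K$, where $Z$ is a $4$--holed sphere. For the curves to be disk-busting, $K$ must run through the holes of $Z$ all the way around the $S^1$ factor, and the obvious way of doing this gives $K$ positive genus. We use spheres which spiral through the holes instead (Section~3), and then entangle them by squares of Gluck twists, which do not change the surface (Sections~4 and~5).

Several of the tools are classical. The criterion in terms of waves and seams in Section~4 goes back to Casson and Gordon and to Kobayashi~\cite{Kobayashi}; see also Hempel~\cite{Hempel}. Our bound on twisting is a multicurve version of the theorem of Masur and Schleimer~\cite{MS} on annular holes in the disk complex. Gluck twists were brought into trisection theory by Gay and Meier~\cite{GM}. For $1$--handle additions and Seifert solids in tri-plane diagrams see~\cite{JMMZ1,JMMZ2}, and for crossingless diagrams see~\cite{Allred}.

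\begin{remark}
We have made no attempt to lower the number $130$, and the least bridge number of a nonstandard example remains unknown. In particular we do not decide the case $b=4$.
\end{remark}

\section{Definitions and basic results}

Everything is smooth. Write $S^4=(\R^2\times\R^2)\cup\{\infty\}$ and draw three rays $\alpha,\beta,\gamma$ from the origin in the first factor. Over the rays lie $3$--balls $B_\alpha,B_\beta,B_\gamma$ with common boundary a sphere $\Sigma$. Their union is the {\em spine}. It cuts $S^4$ into three $4$--balls $X_{\alpha\beta},X_{\beta\gamma},X_{\gamma\alpha}$, the {\em sectors}.

A tangle $t$ in a $3$--ball $Q$ is {\em trivial} if its strands have disjoint {\em bridge disks}, each cobounded by a strand and an arc in $\partial Q$. These arcs are called {\em shadows}. A system of disks in a $4$--ball is {\em trivial} if it is isotopic into the boundary, rel boundary.

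\begin{definition}
A {\em bridge trisection} of $K$ is a position of $K$ in which it meets the three $3$--balls transversely in trivial tangles $T_\alpha,T_\beta,T_\gamma$ and meets each sector in a trivial disk system. Two bridge trisections are {\em diffeomorphic} if a diffeomorphism of $S^4$ permuting the sectors carries one surface to the other.
\end{definition}

The tangles pair up to form unlinks $L_{\alpha\beta},L_{\beta\gamma},L_{\gamma\alpha}$, with $c_1,c_2,c_3$ components. Conversely, three trivial tangles which pair up to form unlinks determine a bridge trisection, and determine $K$ up to isotopy~\cite{MZ}. So we write $\T=(T_\alpha,T_\beta,T_\gamma)$. We also recall that surfaces related by an orientation-preserving diffeomorphism of $S^4$ are isotopic, since the diffeomorphism can be isotoped to be the identity on a ball containing the first surface.

We regard the endpoints of a tangle $t\subset Q$ as punctures of $\partial Q$. A {\em curve} is an essential, nonperipheral, simple closed curve in the punctured sphere. We write $i(\cdot,\cdot)$ for geometric intersection number and $\tau_c$ for the Dehn twist about $c$. A {\em compressing curve} of $t$ is a curve bounding a disk in $Q\setminus t$.

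\begin{definition}
For a bridge trisection $\T$ with $b\ge2$, let $\iota(\T)$ be the minimum of $i(a_\alpha,a_\beta)+i(a_\beta,a_\gamma)$ over all compressing curves $a_\alpha,a_\beta,a_\gamma$ of $T_\alpha,T_\beta,T_\gamma$.
\end{definition}

Since the only choice involved is that of the middle tangle, $\iota$ takes at most three values on a diffeomorphism class.

\begin{lemma} \label{L:Small}
If $\T$ is stabilized, or is a nontrivial connected or distant sum, then $\iota(\T)\le 8$.
\end{lemma}

\begin{proof}
A stabilization creates three shadows, one for each tangle, with disjoint interiors~\cite{MZ}. The boundaries of their neighborhoods are compressing curves, and any two of them meet in at most four points. For a sum, take $a_\beta$ in one summand, and take $a_\alpha$ and $a_\gamma$ in the other.
\end{proof}

\begin{definition}
Let $t\subset Q$ be a trivial tangle. A union $\Lambda$ of disjoint, nonparallel curves is {\em disk-busting} for $t$ if each component of $\partial Q\setminus(t\cup\Lambda)$ is $\pi_1$--injective in $Q\setminus t$. Given a circle $e\subset\partial Q\setminus t$, called the {\em equator}, we say that $t$ is {\em rigid} if both punctured disks bounded by $e$ have at least one puncture and are $\pi_1$--injective in $Q\setminus t$.
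\end{definition}

For example, a nonempty set of vertical strands in $B^2\times I$ is rigid, with equator $\partial B^2\times\{1/2\}$.

\begin{lemma} \label{L:Sum}
Suppose that a disk in $Q\setminus t$, whose boundary crosses $e$ twice, cuts $t$ into two rigid trivial tangles. (Their equators are formed from the two halves of $e$ and a diameter of the disk.) Then $t$ is trivial and rigid.
\end{lemma}

\begin{proof}
Triviality is clear. The group of $Q\setminus t$ and the groups of the two sides of $e$ split compatibly as free products, and a free product of injections is an injection.
\end{proof}

Finally, for curves $a,a'$ crossing a curve $z$, let $d_z(a,a')$ be the distance between their projections to the annular complex of $z$. We use the following standard facts~\cite[Section~2.4]{MM}, \cite{Minsky}. The function $d_z$ satisfies the triangle inequality and is invariant under diffeomorphisms preserving $z$. Up to universal additive constants,
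\[ d_z(a,a')\le i(a,a') \qquad\text{and}\qquad d_z(a,\tau_z^n a)\ge |n|. \]
Given a hyperbolic metric and a fixed curve $\delta$ crossing $z$, the number $d_z(a,\delta)$ can be computed up to bounded additive error as follows: take crossing geodesic lifts of $a$ and $z$, project the first to the second, and divide the length of the projection by the length of $z$.

\section{An extended example} \label{S:Example}

Fix an $(r;c_1,c_2,c_3)$--bridge trisection $(t_\alpha,t_\beta,t_\gamma)$ of $K$. In this section we describe a bridge trisection $\T^0$ of the split union of $K$ with twelve unknotted spheres. It is not itself exotic, but all of our later modifications are made in it.

Let $A=S^1\times[0,1]$ and $\ell=\{1\}\times[0,1]$. Choose small disjoint disks $H_1,H_2$ in the interior of $A$, centered on $\ell$, with $H_1$ below $H_2$, and let $\sigma$ be the segment of $\ell$ between them. Removing their interiors leaves a $4$--holed sphere $Z$, with boundary circles
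\[ h_0=S^1\times\{1\},\qquad h_1=\partial H_1,\qquad h_2=\partial H_2,\qquad h_3=S^1\times\{0\}. \]
Let $x\subset Z$ be a horizontal circle between $H_1$ and $H_2$; it separates $h_1\cup h_3$ from $h_0\cup h_2$. Let $y\subset Z$ be a curve which separates $h_2\cup h_3$ from $h_0\cup h_1$, crosses $x$ twice, and crosses each of $\sigma$ and $\{-1\}\times[0,1]$ once. Both $x$ and $y$ are cores of $A$.

Divide $\Sigma$ by circles of latitude into two polar disks and four annuli, in the order
\[ D,\quad A_1,\quad A_2,\quad A_3,\quad A_4,\quad D'. \]
Identify $A_1$ and $A_2$ with $A$ the right way up, and $A_3$ and $A_4$ with $A$ upside down. Thus $A_2$ and $A_3$ meet along their copies of $h_0$. We write $Z_i,x_i,y_i$ for the copies of $Z,x,y$ in $A_i$.

Think of each $3$--ball of the spine as obtained by revolving a half-disk whose boundary contains the four copies of $\ell$. Revolving a band which joins two of these copies gives a {\em slab} $S_{ij}\cong A\times I$ with ends $A_i$ and $A_j$. We use four slabs:
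\[ S_{13}\subset B_\alpha,\qquad S_{23},\,S_{14}\subset B_\beta,\qquad S_{24}\subset B_\gamma. \]
They fit together in a cycle, and the union of their subsets $Z\times I$ is a hypersurface
\[ P\cong Z\times S^1 \]
lying in the spine. The slab $S_{13}$ surrounds a solid cylinder $C_\alpha\subset B_\alpha$ with ends $D$ and $A_4\cup D'$; the remainder of $B_\alpha$ is a solid torus under $A_2$. Likewise $S_{24}$ surrounds a cylinder $C_\gamma\subset B_\gamma$ with ends $D\cup A_1$ and $D'$; the remainder of $B_\gamma$ lies under $A_3$.

\textbf{The spheres.} On $\ell\cap H_1$ mark eight consecutive groups of four points, called $a_1,a_2,a_3,a_4$ in each group. Let $b_1,\ldots,b_4$ be their images under the reflection of $\ell$ exchanging $H_1$ and $H_2$. A group together with its image is a {\em block}, so we have eight nested blocks. A block has a {\em long} matching, $a_ib_i$ for $i=1,\ldots,4$, and a {\em short} matching, $a_1a_2$, $a_3a_4$, $b_1b_2$, $b_3b_4$. Let $m_\alpha$ be long on blocks $1,2$ and short on the others. Let $m_\gamma$ be long on blocks $3,4$ and short on the others. Draw three tangles, without crossings, in the three half-disks:
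\begin{enumerate}
\item[$(\alpha)$] Take product strands in $S_{13}$, and arcs realizing $m_\alpha$ under $A_2$ and under $A_4$.
\item[$(\gamma)$] Take product strands in $S_{24}$, and arcs realizing $m_\gamma$ under $A_3$ and under $A_1$.
\item[$(\beta)$] Take product strands in $S_{23}$. In $S_{14}$, for each block, join $a_1,a_2\in A_1$ to $a_3,a_4\in A_4$ respectively. Join $a_3,a_4\in A_1$ by a {\em cup} and $a_1,a_2\in A_4$ by a {\em cap}. Do all this inside $H_1\times I$, and do the same with the $b_i$ inside $H_2\times I$.
\end{enumerate}
Each pair of tangles forms a planar link, hence an unlink. Following the strands, we find that each of blocks $1,2$ gives a connected surface with parameters $(16;4,6,8)$, and each of blocks $3,4$ gives one with parameters $(16;6,4,8)$. Each of blocks $5,\ldots,8$ gives two connected surfaces, one through the $a_i$ and one through the $b_i$, with parameters $(8;3,3,4)$. As $\chi=c_1+c_2+c_3-b$, these twelve surfaces are spheres. Together they have parameters $(128;44,44,64)$.

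Shade the intervals $a_1a_2$, $a_3a_4$, $b_1b_2$, $b_3b_4$ in all blocks and all copies of $\ell$, and extend this to a checkerboard shading of the half-disks. Each {\em shaded region} is either a bridge disk for a short arc, cup or cap, or a strip between two parallel strands. The half-disks lie in an equatorial $S^3\subset S^4$ which meets each sector in a $3$--ball. We choose the trivial disks in these $3$--balls, so that the twelve spheres lie in $S^3$. The shading extends over $S^3$, and each sphere is the entire boundary of one shaded solid. By Alexander's theorem these solids are $3$--balls. They meet the spine only in the shaded regions, so {\em the spheres bound disjoint $3$--balls which miss $P$.}

\textbf{The surface $K$.} Put $t_\alpha$ under $D$ in $B_\alpha$ and $t_\gamma$ under $D$ in $B_\gamma$. In $B_\beta$, run $2r$ vertical strands from $D$ to $D'$. Under $D'$, put a reflected copy of $t_\beta$ in both $B_\alpha$ and $B_\gamma$. Drawing $t_\beta$ as $r$ small arcs, we recognize $r$ elementary stabilizations (see also Lemma~\ref{L:Tube}). So this is a $(2r;c_1,c_2,c_3+r)$--bridge trisection of $K$. We call its strands the {\em base strands}. Placing them on the far side of the axis from the half-disks, we get a distant sum $\T^0$, in which $K$ misses both $P$ and the twelve $3$--balls.

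\textbf{Six balls.} For every block, whatever its matchings, draw arcs $\lambda_i\subset A$ from $a_i$ to $b_i$. Draw them disjointly, just to the east of $\ell$. They cross $x$ and $y$ once each, and they serve as shadows for the long arcs. For each block there is a rectangle $R\subset S_{14}$ bounded by $\lambda_1\subset A_1$, $\lambda_3\subset A_4$, and the strands from $a_1$ to $a_3$ and from $b_1$ to $b_3$. We take these rectangles disjoint, with interiors east of the half-disk. Each meets $H_j\times I$ in one disk, which we call a {\em wall}.

We now specify six disjoint balls $Q_1,\ldots,Q_6$ in the spine. In each we single out two strands called {\em sources} and two called {\em targets}.
\begin{enumerate}
\item For $j=1,2$, start with $H_j\times I\subset S_{14}$. For blocks $5,6$, remove a neighborhood of the wall. For each other block, remove a neighborhood of the wall together with the adjoining shaded strip, including both of its strands. What is left is $Q_j$. The sources are its two remaining strands from $A_1$ to $A_4$, which belong to blocks $5,6$; the shaded strips give their bridge disks. The targets are the cup and cap of block~$1$.
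\item Let $\Delta\subset A$ be a disk neighborhood of $H_1\cup\sigma\cup H_2$. Start with a half-ball in $B_\alpha$ under $\Delta\subset A_2$, containing the arcs of $m_\alpha$. For each shaded strip between long arcs, remove a thin half-ball containing the strip and the bridge disks of its two arcs. What is left is $Q_3$. The sources are $a_1a_2$ and $b_1b_2$ of block~$7$. The targets are $a_1a_2$ and $a_3a_4$ of block~$3$.
\item Define $Q_4\subset B_\gamma$ in the same way, under $\Delta\subset A_3$. The sources are $a_3a_4$ and $b_3b_4$ of block~$8$. The targets are $a_1a_2$ and $a_3a_4$ of block~$1$.
\item Let $Q_5=C_\alpha$ and $Q_6=C_\gamma$. The sources in $Q_5$ are the arcs $a_3b_3$ of blocks $1,2$. The sources in $Q_6$ are the arcs $a_1b_1$ of blocks $3,4$. In both, the targets are one base strand under $D$ and one under $D'$.
\end{enumerate}
The interiors of the $Q_k$ miss $P$. The balls $Q_1,Q_2,Q_5,Q_6$ have equators separating their two ends. The equators of $Q_3$ and $Q_4$ separate the punctures in $H_1$ from those in $H_2$, crossing $\sigma$ once. Every piece that we removed consists of one or two parallel strands passing from one side of the equator to the other.

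A source belongs to two of the three unlinks. The property of the example that we need is the following.

\begin{lemma} \label{L:Sources}
For each source $u\subset Q_k$ and each of the two unlinks containing $u$, the component through $u$ bounds a disk in the corresponding $3$--sphere, with interior disjoint from the unlink, such that:
\begin{enumerate}
\item the disk meets $Q_k$ exactly in a bridge disk for $u$, which is the same for both unlinks;
\item the disk misses $Q_l$ for $l<k$, and meets $Q_l$ for $l>k$ only in shaded regions;
\item the disks of different sources in one $3$--sphere are disjoint, and miss all targets.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k\le4$ the source lies in one of blocks $5,\ldots,8$. We use the union of the shaded regions along its component, which is a chain of strips with a bridge disk at each end. For $k=1,2$ this chain passes through $S_{14}$ once, along the strip adjacent to $u$. For $k=3,4$ it begins at $u$ and ends in $Q_5$ or $Q_6$ respectively. If it passes through $S_{14}$, it does so along a strip which was removed in forming $Q_1$ or $Q_2$.

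Let $k=5$. In $L_{\alpha\beta}$ take the bridge disk of $u$, then $R$, then $\lambda_1\times I$ in $S_{13}$ and in $S_{23}$, and finally the bridge disk of $a_1b_1$ under $A_2$. In $L_{\gamma\alpha}$ take the bridge disk of $u$, then $\lambda_3\times I\subset S_{24}$, then the bridge disk of $a_3b_3$ under $A_2$.

Let $k=6$. In $L_{\beta\gamma}$ take the bridge disk of $u$, then $R$, then $\lambda_3\times I$ in $S_{24}$ and in $S_{23}$, and finally the bridge disk of $a_3b_3$ under $A_3$. In $L_{\gamma\alpha}$ take the bridge disk of $u$, then $\lambda_1\times I\subset S_{13}$, then the bridge disk of $a_1b_1$ under $A_3$.

The walls and the bridge disks of long arcs were removed in forming $Q_1,\ldots,Q_4$, so these last four disks meet no $Q_l$ with $l\ne k$. The twelve sources lie on the twelve different spheres, and the remaining assertions can be read off from the descriptions just given.
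\end{proof}

We call these the {\em source disks}.

\section{Theorems about compressing curves of trivial tangles}

Throughout this section $t$ is a trivial tangle in a ball $Q$. The first theorem says what disk-busting curves are good for, and the second shows how to produce them.

\begin{theorem} \label{T:Twist}
Let $\Lambda$ be disk-busting for $t$, and for each component $z$ of $\Lambda$ fix a curve $\delta_z$ crossing $z$. There is a constant $C$ such that every compressing curve $a$ of $t$ crosses some component $z$ of $\Lambda$ with $d_z(a,\delta_z)\le C$.
\end{theorem}

\begin{proof}
Replace the punctures by geodesic boundary components, to get a compact hyperbolic surface $F$ in which $\Lambda$ is geodesic. The group $G=\pi_1(Q\setminus t)$ is free. Choose a Lipschitz map $f$ from the universal cover $\widetilde F$ to a Cayley tree of $G$, equivariant with respect to $\pi_1F\to G$. The lifts of $\Lambda$ cut $\widetilde F$ into convex pieces. Their stabilizers inject into $G$, and finitely generated subgroups of free groups are undistorted. So the restrictions of $f$ to the pieces are quasi-isometric embeddings, with uniform constants.

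A compressing curve $a$ must cross $\Lambda$. A geodesic lift $\widetilde a$ crosses a bi-infinite sequence of lifts $z_i$ of components of $\Lambda$. Let $s_i$ be the common perpendicular from $z_i$ to $z_{i+1}$, and let $w_i\subset z_i$ join the end of $s_{i-1}$ to the beginning of $s_i$. The path $\cdots w_is_iw_{i+1}s_{i+1}\cdots$ is invariant under the deck transformation corresponding to $a$.

The lengths of the $s_i$ have a positive lower bound independent of $a$, so $z_{i\pm1}$ project to sets of bounded diameter in $z_i$. The ends of $\widetilde a$ lie behind $z_{i-1}$ and $z_{i+1}$. Hence the length of $w_i$ agrees, up to bounded error, with the length of the projection of $\widetilde a$ to $z_i$. If the conclusion fails for $a$ with a large value of $C$, then all the $w_i$ are long.

Each subpath $w_is_iw_{i+1}$ lies in one piece. It is a uniform quasigeodesic, since its corners are right angles and $s_i$ is not short. Its image under $f$ is therefore a uniform quasigeodesic. So the image of the whole path is a local quasigeodesic, with constants independent of $a$ and $C$, on a scale which tends to infinity with $C$. For $C$ large, the local-to-global principle makes it a quasigeodesic, so it is unbounded. But $a$ is trivial in $G$, so the image is periodic. This is a contradiction.
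\end{proof}

Now suppose that $t$ has at least five strands. Fix disjoint shadows for them, and regard the strands as these shadows pushed slightly into $Q$. Let $u_1,u_2,v_1,v_2$ be four distinct strands, and let $\beta_j$ be the shadow of $u_j$. Let $\rho_1,\rho_2\subset\partial Q$ be disjoint arcs, meeting the shadows only at their ends, with $\rho_j$ joining the interior of $\beta_j$ to the interior of the shadow of $v_j$. Pushing neighborhoods of the $\rho_j$ into $Q$ gives two bands. Surgery on them turns $t$ into another trivial tangle $t'$.

\begin{theorem} \label{T:Rigid}
Let $e$ be an equator having, on each side, at least two endpoints of strands other than $u_1,u_2$. Then there is a curve $c$, the boundary of a neighborhood of the union of $\beta_1$, $\beta_2$ and an arc joining them, such that $\tau_c^{n}(t')$ is rigid for all large $n$.
\end{theorem}

\begin{proof}
The surgery replaces $u_j,v_j$ by two strands with shadows $p_j,p_j'$. After a small isotopy, $p_j\cup\beta_j\cup p_j'$ is an embedded arc disjoint from the other shadows. Choose a pants decomposition $\mathcal P$ of the punctured sphere, disjoint from the shadows of $t'$, which includes the curve around each shadow and the curve $m_j$ around $p_j\cup\beta_j\cup p'_j$. Its curves bound disjoint disks in $Q\setminus t'$.

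Call a pair of pants {\em inner} if it has no punctures. Call a measured lamination {\em tight} if its intersection numbers with the three boundary curves of each inner pair of pants satisfy the strict triangle inequalities. This is an open condition in $\PML$. A tight curve crosses every curve of $\mathcal P$, and in each inner pair of pants it contains a {\em seam} joining any two boundary curves.

First we show that a tight curve crosses every compressing curve $a$ of $t'$. We may assume $a\notin\mathcal P$. Make a disk bounded by $a$ meet the disks of $\mathcal P$ minimally. An outermost subdisk gives a {\em wave}: an essential arc of $a$ in a pair of pants, with both ends on one boundary curve, which closes up along that curve to a loop that is null-homotopic in $Q\setminus t'$. In a twice-punctured disk such a loop would encircle one puncture, which is impossible. So the wave lies in an inner pair of pants, where it crosses the seam joining the other two boundary curves.

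Let $F_0$ be the complement in the punctured sphere of neighborhoods of $\beta_1$ and $\beta_2$. It contains a tight multicurve. To build one, take one seam of each kind in each inner pair of pants, and one essential arc in each twice-punctured disk. Inside $m_j$, do this as follows. The curve around $\beta_j$ has two seams joining the curves around $p_j$ and $p_j'$; replace one of these by two arcs running out to $m_j$. The result misses $\beta_j$.

Thus the tight laminations form a nonempty open subset of $\PML(F_0)$. The hypothesis on $e$ ensures that it cannot be isotoped off $F_0$. It therefore meets every lamination filling $F_0$, and so the condition $i(\cdot,e)>0$ is open and dense in $\PML(F_0)$. Every orbit of the pure mapping class group of $F_0$ is dense in $\PML(F_0)$~\cite{FLP}. So there is a tight curve $c$ of the required form with $i(c,e)>0$.

Now $\tau_c^{-n}(e)$ converges projectively to $c$, and so is tight for large $n$. For such $n$, the curve $e$ crosses every compressing curve of $\tau_c^n(t')$. By the loop theorem, both sides of $e$ are $\pi_1$--injective.
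\end{proof}

\section{Theorems about modifications of the spine}

We need three ways of changing a bridge trisection while keeping control of the surface. We state the first two for $T_\alpha$; they hold equally for the other tangles.

\begin{lemma}[Tubing] \label{L:Tube}
Let a band in the interior of $B_\alpha$ join strands $u$ and $v$ of $T_\alpha$, and suppose that surgery on it gives a trivial tangle $T_\alpha'$. Suppose that in each of $L_{\alpha\beta}$ and $L_{\gamma\alpha}$, the component through $u$ does not contain $v$, and bounds a disk whose interior misses the link and the band. Then $(T'_\alpha,T_\beta,T_\gamma)$ is a bridge trisection of the surface obtained by attaching a $1$--handle along the band.
\end{lemma}

\begin{proof}
Thicken the band in the direction normal to $B_\alpha$ to get a $3$--dimensional $1$--handle, and surger the surface along it. The new surface meets $B_\alpha$ in $T_\alpha'$. In each adjacent sector, two of the trivial disks are joined by a copy of the band. We can take one of the two to be a push-in of the given disk. That disk and the band can then be retracted into the other disk, so the disk system is still trivial.
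\end{proof}

\begin{lemma}[Even twisting] \label{L:Gluck}
Let $Q\subset B_\alpha$ be a ball meeting $T_\alpha$ in a tangle $t$. Let $c\subset\partial Q$ be a curve which, in each of $\partial X_{\alpha\beta}$ and $\partial X_{\gamma\alpha}$, bounds a disk with interior outside $Q$ and disjoint from the link. Suppose that replacing $t$ by $\tau_c^{2n}(t)$ gives a trivial tangle $T_\alpha'$. Then $(T_\alpha',T_\beta,T_\gamma)$ is a bridge trisection. The old surface is carried to the new one by an orientation-preserving diffeomorphism of $S^4$ which is the identity on the part of the spine outside the interior of $Q$.
\end{lemma}

\begin{proof}
Push $c$ into the interior of $Q$, and push the interiors of the two disks into their sectors. This gives a sphere disjoint from the surface, which meets the spine only in $c$. It has a neighborhood $S^2\times B^2$ meeting the spine in $c\times B^2$, with the framing of $c$ induced by $\partial Q$.

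Remove this neighborhood and reglue it by $(p,\theta)\mapsto(r_{\pm 2n\theta}(p),\theta)$, where $r_\theta$ is the rotation of $S^2$ preserving the equator $c$. In $B_\alpha$ this is the Dehn surgery on $c$ which, for the appropriate sign, changes $t$ to $\tau_c^{2n}(t)$. In each adjacent sector the change takes place in a half-ball disjoint from the trivial disks. There we carve out an unknotted disk, creating a $1$--handle, and attach a $2$--handle running over it once. The half-ball remains a half-ball, so we again have a bridge trisection.

Finally, $\theta\mapsto r_{2n\theta}$ is null-homotopic in $SO(3)$. So the gluing map extends over $S^2\times B^2$, which gives the diffeomorphism.
\end{proof}

The third modification uses the hypersurface $P$ of Section~\ref{S:Example}. For a diffeomorphism $\phi$ of $Z$ which is the identity near $\partial Z$, let $\phi^{ij}$ be the diffeomorphism of $\Sigma$ given by $\phi$ on $Z_i$ and $Z_j$ and by the identity elsewhere. If the tangles miss $P$, then extending by $\phi\times\mathrm{id}$ over a slab shows that
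\begin{equation} \label{E:Extend}
\phi^{13}T_\alpha=T_\alpha,\qquad \phi^{23}T_\beta=\phi^{14}T_\beta=T_\beta,\qquad \phi^{24}T_\gamma=T_\gamma.
\end{equation}

\begin{theorem}[Regluing] \label{T:Reglue}
Let $(T_\alpha,T_\beta,T_\gamma)$ be a bridge trisection of a surface $K'$ disjoint from $P$. Suppose that $K'$ is carried to the surface $K$ of Section~\ref{S:Example} by a diffeomorphism of $S^4$ which is the identity near $P$. Then for any $\xi,\eta$ as above, $(\xi^{24}T_\alpha,\,T_\beta,\,\eta^{13}T_\gamma)$ is a bridge trisection of $K$ with the same parameters.
\end{theorem}

\begin{proof}
Apply $\xi^{-1}$ on all four $Z_i$. By~(\ref{E:Extend}), this takes the triple to $(T_\alpha,T_\beta,\phi^{13}T_\gamma)$, where $\phi=\xi^{-1}\eta$.

The hypersurface $P$ is two-sided. One side lies in $X_{\alpha\beta}$ along $S_{23}$, $S_{13}$ and $S_{14}$, and lies in $X_{\gamma\alpha}$ along $S_{24}$. Cut $S^4$ along $P$ and reglue by $\phi\times\mathrm{id}$. Since $P$ lies in the spine, no sector is cut, and the three sectors with their disks are merely reassembled. The ball $B_\gamma\subset\partial X_{\gamma\alpha}$ lies on the same side of $P$ as $X_{\alpha\beta}$ along $Z_2$ and $Z_4$, and on the opposite side along $Z_1$ and $Z_3$. So, with the appropriate direction of gluing, $K'$ becomes the surface with bridge trisection $(T_\alpha,T_\beta,\phi^{13}T_\gamma)$.

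The given diffeomorphism descends to the reglued manifold, so it remains to see what the regluing does to $K$. The same description applies, with only the base strands present. But then $A_1$ and $A_3$ have no punctures, so $\phi^{13}$ is isotopic to a power of the twist about $\partial D$. This circle bounds a disk in $B_\gamma$ missing the base strands. So the bridge trisection of $K$ is unchanged.
\end{proof}

\section{The main results}

We first construct the bridge trisection promised in the introduction.

\begin{proposition} \label{P:Busting}
There is a $(2r+128;\,c_1+36,\,c_2+36,\,c_3+r+56)$--bridge trisection $(T_\alpha,T_\beta,T_\gamma)$ satisfying the hypotheses of Theorem~\ref{T:Reglue}, such that $x_2$ is disk-busting for $T_\alpha$, $y_3$ is disk-busting for $T_\gamma$, and $x_2\cup y_3$ is disk-busting for $T_\beta$.
\end{proposition}

\begin{proof}
We modify $\T^0$ in two steps, and then check the three conditions.

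\textbf{Tubing.} The tangle in each $Q_k$ is trivial. Choose bridge disks for it which include those of Lemma~\ref{L:Sources}, so that each shaded region in $Q_k$ is either one of these bridge disks or a push-in of a strip between two parallel shadows. The shadows and these strips form a disjoint union of arcs and disks in $\partial Q_k$. So we can join the shadows of the two sources to those of the two targets by disjoint arcs $\rho_1,\rho_2$ in the complement. The resulting bands miss $P$, and away from their ends they miss the shaded regions. By Lemma~\ref{L:Sources} they also miss the interiors of all the source disks.

Surger all twelve bands. By Lemma~\ref{L:Tube} we get a bridge trisection of a surface $K'$. Each unlink has lost eight components, which gives the stated parameters.

The $1$--handles join each of the eight spheres of blocks $5,\ldots,8$ to the sphere of block $1$ or~$3$. They join each of the spheres of blocks $1,\ldots,4$ to $K$. They miss the interiors of the twelve $3$--balls, which meet the spine only in shaded regions. So the $3$--balls and $1$--handles together form four disjoint $3$--balls missing $P$, each meeting $K$ in one disk. Pushing across them isotopes $K'$ to $K$ in the complement of $P$.

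\textbf{Twisting.} We treat $Q_1,\ldots,Q_6$ in this order. The equator of each satisfies the hypothesis of Theorem~\ref{T:Rigid}. At the $k$th step that theorem gives a curve $c\subset\partial Q_k$, enclosing the shadows of the two sources and an arc between them, and an even power of $\tau_c$ which makes the tangle in $Q_k$ rigid.

Consider either of the two $3$--spheres containing $Q_k$, and in it the parts of the two source disks which lie outside $Q_k$. They meet $\partial Q_k$ in the two shadows. Their interiors are disjoint from the current link, because they miss the bands and the balls $Q_l$ with $l<k$. Take the union of these two disks with the connecting arc. The frontier of its neighborhood outside $Q_k$ is a disk which is bounded by $c$ and misses the link.

The tangle containing $Q_k$ stays trivial after twisting, since it is assembled from trivial tangles along disks, as we recall below. So Lemma~\ref{L:Gluck} applies, and its diffeomorphism is the identity near $P$. After six steps we have a bridge trisection $(T_\alpha,T_\beta,T_\gamma)$ which satisfies the hypotheses of Theorem~\ref{T:Reglue} and is rigid in every $Q_k$.

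\textbf{The tangles $T_\alpha$ and $T_\gamma$.} Use $x_2$ as the equator of $B_\alpha$. The half-ball under $\Delta\subset A_2$ is cut off by a disk whose boundary crosses $x_2$ twice. The tangle in this half-ball is assembled, as in Lemma~\ref{L:Sum}, from the tangle in $Q_3$ and pairs of parallel strands. Since $x$ is a core of $A$, the equator of the remaining ball separates $D\cup A_1$ from $A_3\cup A_4\cup D'$. The tangle in that ball is assembled in the same way from the tangle in $Q_5$ and the product strands of $S_{13}$. By Lemma~\ref{L:Sum}, $T_\alpha$ is rigid with equator $x_2$; that is, $x_2$ is disk-busting.

We used only that $x$ is a core of $A$ crossing $\sigma$ once. So the same argument, with $Q_4$ and $Q_6$, shows that $y_3$ is disk-busting for $T_\gamma$.

\textbf{The tangle $T_\beta$.} The ball $B_\beta$ is the union of $Z\times I\subset S_{23}$ and three solid cylinders $N_1,N_2,N_3$, where $N_j$ is attached along $h_j\times I$. The first two contain product strands. The tangle in $N_3$ is assembled from those in $Q_1$ and $Q_2$ and from parallel strands. So all three are rigid. Writing $G_j=\pi_1(N_j\setminus T_\beta)$, we have
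\[ \pi_1(B_\beta\setminus T_\beta)=G_1*G_2*G_3. \]
We choose the base paths in $Z$ so that $x=h_1h_3$, $y=h_3h_2$ and $h_0=h_1h_3h_2$.

By Lemma~\ref{L:Sum}, $T_\beta$ is rigid with equator $A_2\cap A_3$. Two of the three pieces of $\Sigma\setminus(x_2\cup y_3)$ are $\pi_1$--injective subsurfaces of the two sides of this equator, so they are $\pi_1$--injective in $B_\beta\setminus T_\beta$.

The middle piece consists of the punctured disks $H_2\subset A_2$ and $H_1\subset A_3$, attached to a $4$--holed sphere bounded by $h_2$, $x_2$, $h_1$ and $y_3$. Let $J_2$ and $J_1$ be the groups of these two punctured disks. The group of the middle piece is
\[ J_1*J_2*\langle x\rangle=J_1*J_2*\langle h_1^{-1}x\rangle. \]
By rigidity, $J_1$ injects into $G_1$, $J_2$ injects into $G_2$, and $h_1^{-1}x$ maps to the nontrivial element $h_3$ of the free group $G_3$. So the middle piece is $\pi_1$--injective as well.
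\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:General}]
Start with the bridge trisection of Proposition~\ref{P:Busting}. Let $\xi=\tau_x^n$ and $\eta=\tau_y^n$, and set
\[ \T_n=(\xi^{24}T_\alpha,\;T_\beta,\;\eta^{13}T_\gamma). \]
By Theorem~\ref{T:Reglue}, this is a bridge trisection of $K$ with the stated parameters. We measure twisting about $x_2$ against the curve $y_2$, and twisting about $y_3$ against the curve $x_3$. Below, $O(1)$ denotes a bound independent of $n$ and of the compressing curves.

Let $a_\alpha,a_\beta,a_\gamma$ be compressing curves of the three tangles of $\T_n$. Then $a_\alpha=\xi^{24}(a)$ for some compressing curve $a$ of $T_\alpha$. By Theorem~\ref{T:Twist}, $a$ crosses $x_2$ and $d_{x_2}(a,y_2)=O(1)$. The diffeomorphism $\xi^{24}$ preserves $x_2$ and takes $y_2$ to $\tau_{x_2}^{\pm n}(y_2)$. So $a_\alpha$ crosses $x_2$ and
\[ d_{x_2}(a_\alpha,y_2)\ge n-O(1). \]
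In the same way, $a_\gamma$ crosses $y_3$ and
\[ d_{y_3}(a_\gamma,x_3)\ge n-O(1). \]

Now apply Theorem~\ref{T:Twist} to $T_\beta$ and $x_2\cup y_3$. There are two possibilities. If $a_\beta$ crosses $x_2$ with $d_{x_2}(a_\beta,y_2)=O(1)$, then $i(a_\alpha,a_\beta)\ge n-O(1)$. If $a_\beta$ crosses $y_3$ with $d_{y_3}(a_\beta,x_3)=O(1)$, then $i(a_\beta,a_\gamma)\ge n-O(1)$. Hence $\iota(\T_n)\ge n-C$.

As $\iota$ takes at most three values on each diffeomorphism class, infinitely many classes occur. By Lemma~\ref{L:Small}, $\T_n$ is neither stabilized nor a nontrivial sum once $n>C+8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Unknot}]
Apply Theorem~\ref{T:General} to the $(1;1,1,1)$--bridge trisection of the unknotted sphere.
\end{proof}

\end{document}
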